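# Low-degree subvarieties of general complete intersections

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X\subset\mathbb P^N$ be a general complete intersection of dimension $n$, defined by equations of degree at least $d\ge 9n^6$. We prove that every positive-dimensional subvariety of $X$ of degree at most $d\deg X/(9n^6)$ is the intersection of $X$ with a subvariety of $\mathbb P^N$. In particular, those of minimal degree are exactly the linear sections. The order $d\deg X$ of this range is optimal. The proof extends the principle, used by Ballico and Bernardi for Waring decompositions, that a dependence among few points is carried by a curve. We also answer a question of Picoco and prove the Levinson–Ullery conjecture on Cayley–Bacharach sets.

## 1. Introduction

We work over $\mathbb C$, except in Theorems D and E. Subvarieties are closed and integral.

Let $X\subset\mathbb P^N$ be a smooth complete intersection of dimension $n$ and multidegree $(d_1,\dots,d_r)$. Put
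$$D=d_1\cdots d_r,\qquad d=\min_i d_i .$$
Call a subvariety $Y\subset X$ a **section** of $X$ if there is a variety $W\subset\mathbb P^N$, meeting $X$ properly, with $X\cdot W=Y$ as cycles. Equivalently, $Y=X\cap W$ and the intersection is generically transverse. In that case $\deg Y=D\deg W$.

By the Noether–Lefschetz theorem, every curve on a very general complete intersection surface of large degree is a section. Griffiths and Harris [GH] asked whether the same holds on very general hypersurfaces of degree $d\ge6$ in $\mathbb P^4$, and conjectured that $d$ divides the degree of every curve. Voisin [V1] found curves that are not complete intersections with a surface. The problem is then to determine up to what degree all subvarieties are sections.

### Previous results

* Wu [Wu] proved that on a general threefold of degree $d\ge 6$ in $\mathbb P^4$, curves of degree at most $2d-2$ are plane sections.
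* Chen and Yang [CY] treated general hypersurfaces of any dimension. Positive-dimensional subvarieties of degree at most $d+2$ are linear sections if $d\ge2n$. Those of degree at most $sd$ are sections if $d\ge d_0(s,n)$.
* Huang, Kadets and Martin [HKM] proved an analogue for cycles of degree $sd$ defined over the function field of the space of hypersurfaces, when $d\ge4sn+3s^3-s^2+1$.
* Paulsen [Pa] proved the divisibility conjecture for hypersurfaces for a set of degrees of positive density.
* For general complete intersections, Chen, Church and Zhao [CCZ] proved that $\deg Y\ge D$ for all positive-dimensional $Y$, when $d\ge 2^{27r(n+r)^2}(n+r)^{6(n+r)}$.

The last result leaves open whether the subvarieties of minimal degree are linear sections. See [CCZ, Question 6.7] and [CY], where the hypersurface case is answered.

### New results

**Theorem A.** *Let $X$ be general, and let $Y\subset X$ be a subvariety of positive dimension and codimension $c\ge1$. Suppose that, for some real $\sigma\ge1$,*
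$$\deg Y\le\sigma D\qquad\text{and}\qquad d\ge 9(c+1)^6\sigma .$$
*Then $Y$ is a section of $X$. In particular, $D$ divides $\deg Y$.*

Taking $\sigma=1$ settles the question above for all complete intersections of large multidegree. It also replaces the threshold of [CCZ] by one that is polynomial in $n$ and independent of $r$.

**Corollary.** *If $X$ is general and $d\ge9n^6$, every positive-dimensional subvariety of $X$ has degree at least $D$. Equality holds exactly for the sections by linear spaces.*

For hypersurfaces we obtain a much better constant.

**Theorem B.** *On a general hypersurface of degree $d$, every subvariety of positive dimension, codimension $c\ge1$ and degree less than $d(d-4c+2)/4$ is a section.*

Thus one may take $d_0(s,n)=4s+4n-5$ in [CY]. For fixed $n\ge 3$ and $r$, the ranges in Theorems A and B are optimal up to a constant factor.

**Theorem C.** *If $n\ge3$ and $d\ge r+3$, a general $X$ contains an integral curve of degree less than $(r+1)dD$ that is not a section.*

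For a general threefold of degree $d\ge4$ in $\mathbb P^4$, the least degree of a curve that is not a section therefore lies between $d(d-6)/4$ and $2d^2$. We do not determine the best constants, nor do we prove the divisibility conjecture for curves of arbitrary degree.

### The method

Ballico and Bernardi [BB] compare two short decompositions of a form through the following fact, their Lemma 2. If a finite scheme of length at most $2k+1$ fails to impose independent conditions in degree $k$, then the whole failure is carried by a line. We extend this to curves of any degree.

A finite set satisfies the Cayley–Bacharach condition $CB(k)$ if every form of degree $k$ vanishing at all but one of its points also vanishes at the last.

**Theorem D.** *Work over any algebraically closed field, and let $k\ge0$ and $h\ge1$ be integers. Let $Z\subset\mathbb P^N$ be a finite scheme with $h^1(\mathcal I_Z(k))>0$ and $\deg Z<h(k+3-h)$. Then there is a subscheme $C$ of pure dimension one and degree $s<h$ such that*
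$$h^1(\mathcal I_{Z\cap C}(k))=h^1(\mathcal I_Z(k)),\qquad \deg Z\ge s(k+3-s).$$
*In particular, a nonempty $CB(k)$ set of fewer than $h(k+3-h)$ points lies on a reduced curve of degree at most $h-1$.*

This answers [Pi, Question 1.1]. The last assertion was known in the plane [LoP] and for $h\le5$ [Pi], and an asymptotic version was known for $k\gg h$ [Ba].

A related splitting argument proves [LU, Conjecture 1.2], previously known in special cases [LU] and for $k\gg e$ [Ba].

**Theorem E.** *Over an algebraically closed field, let $\Gamma$ satisfy $CB(k)$, with $k\ge1$ and $|\Gamma|\le(e+1)k+1$. Then $\Gamma$ lies on a union of positive-dimensional linear spaces whose dimensions sum to at most $e$.*

To prove Theorems A and B, write $X=M\cap F$, where $F$ is one of the defining hypersurfaces. A generic zero-dimensional slice of $Y$ is a Cayley–Bacharach set. We show that its dependence is carried by a curve in $M$. As the slice moves, these curves sweep out a variety $V\subset M$ with $Y=F\cdot V$. This removes one equation, and we repeat.

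Slicing and lifting are also used in [HKM], and our lifting argument is a variant of the focal method of [CC].

We use repeatedly that a proper subvariety of $\mathbb P^N$ of degree $b$ is cut out set-theoretically by forms of degree $b$, namely by cones over it.

## 2. Proof of Theorem D

That a plateau in the Hilbert function produces a curve is an idea of Davis and of Bigatti–Geramita–Migliore [BGM]. We give the full argument.

Replacing $h$ by $k+3-h$ if that is smaller, assume $h\le(k+3)/2$. Let $S$ be the polynomial ring and $I$ the saturated ideal of $Z$. Choose a linear form $\ell$ vanishing nowhere on $Z$, and denote reduction modulo $\ell$ by a bar. Put $a_i=\dim(\bar S/\bar I)_i$. Then
$$\deg Z=\sum_i a_i,\qquad h^1(\mathcal I_Z(k))=\sum_{i>k}a_i,$$
so $a_{k+1}\ge1$. By Macaulay's theorem [BH, 4.2.10], once $a_i\le i$, the sequence is non-increasing from $i$ on.

**Finding a plateau.** Let $s$ be the largest integer in $[1,h]$ such that $a_{k+2-j}\ge j$ for $1\le j\le s$. Since $a_{k+2-s}\ge s$, Macaulay's theorem gives $a_i\ge\min(i+1,s)$ for $0\le i\le k+2-s$. Hence
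$$\deg Z\ge\sum_{i=0}^{k+2-s}\min(i+1,s)+\sum_{j=1}^{s-1}j=s(k+3-s).$$
So $s<h$, and $t:=k+1-s$ satisfies $t\ge s$. Maximality of $s$ gives $a_t\le s\le t$. Therefore $s\le a_{t+1}\le a_t\le s$, that is, $a_t=a_{t+1}=s$.

**Producing the curve.** Let $J$ be the ideal generated by $I_{\le t}$. By Macaulay's theorem and the inclusion $\bar J\subset\bar I$, the Hilbert function of $\bar S/\bar J$ equals $s$ in degrees $t$ and $t+1$. By Gotzmann's persistence theorem [BH, 4.3.3], it equals $s$ in every degree $\ge t$.

In those degrees, $\bar J$ thus agrees with the saturated ideal of a finite scheme of length $s\le t$. Hence $\bar J$ is $t$-regular, and the syzygies of its minimal generators are generated in degrees $\le t+1$.

Lift these generators to $g_i\in J$. Since $I\cap(\ell)=\ell I$, induction on the degree shows that the $g_i$ generate $J$. If $\sum\bar b_i\bar g_i=0$ is a syzygy of degree $\le t+1$, then $\sum b_ig_i=\ell g$ with $g\in I_{\le t}\subset J$, so the syzygy lifts. All syzygies therefore lift, which means that $\ell$ is a nonzerodivisor on $S/J$.

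Thus $J$ is saturated and $t$-regular. It defines a scheme $T\supset Z$ of dimension one and degree $s$, with $H^1(\mathcal I_T(k))=0$.

**The curve carries the failure.** Obtain $C$ from $T$ by removing isolated and embedded points. The sheaf $\mathcal I_C/\mathcal I_T$ has finite length, and it surjects onto $\ker(\mathcal O_Z\to\mathcal O_{Z\cap C})$. Every section of $\mathcal O_T(k)$ comes from $S_k$. So the image of $S_k$ in $H^0(\mathcal O_Z(k))$ contains the kernel of restriction to $Z\cap C$. This gives the equality of the two $h^1$'s.

For a nonempty $CB(k)$ set, removing any point lowers $h^1$ by one. Hence $h^1>0$, and the set lies on $C_{\rm red}$. ∎

Note that $C_{\rm red}$ is the one-dimensional part of the zero set of $I_{\le t}$. In characteristic zero, it is therefore defined over any field over which $Z$ is defined.

## 3. Finding the curve in an arbitrary variety

For Theorem A we need a version of Theorem D that improves with the degree of the ambient variety. We write $g(C')$ for the geometric genus of an integral curve $C'$.

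**Proposition 1.** *Let $P$ be a smooth complex projective variety of dimension $q\ge2$, with a very ample divisor $H$, both defined over a subfield $K\subset\mathbb C$. Assume that every positive-dimensional subvariety of $P$ has degree at least $\alpha>0$. Let $\Gamma$ consist of the $\delta$ conjugates of a point algebraic over $K$. Choose $\rho\ge1$ with $\rho^2\ge\delta/\alpha$, and put $\tau=q^3\rho$.*

*Suppose that $\Gamma$ fails to impose independent conditions on $|K_P+kH|$ for some integer $k>\tau$. Then $\Gamma$ lies on a reduced curve $C$, defined and irreducible over $K$, such that*
$$\deg C\le\frac{\delta}{k-\tau},\qquad 2g(C')-2\le (K_P+\tau H)\cdot C'$$
*for every complex component $C'$ of $C$.*

We cut down log canonical (lc) centres, following Angehrn–Siu, Kawamata and Helmke. This technique was applied to many points in [CCZ, Theorem C]. Working over $K$ makes all points of $\Gamma$ behave alike, which is what produces a curve through all of them.

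We use the following facts about an effective $\mathbb Q$-divisor $\Delta$ on $P$.

1. **Minimal centres.** If $(P,\Delta)$ is lc but not klt at $p$, there is an lc centre $Z_p$ through $p$ contained in all the others [Ka1, Proposition 1.5]. If $\dim Z_p=j\ge1$, then $\operatorname{mult}_pZ_p\le\binom{q-1}{j-1}$ [He, Theorem 4.3]. We put $Z_p=P$ in the klt case.
2. **Connectedness.** On a log resolution, the union of the divisors of log discrepancy $\le0$ meets each fibre in a connected set [KM, Theorem 5.48].
3. **Nadel vanishing.** If $\Delta\sim_{\mathbb Q}tH$ with $t<k$, then $H^1(\mathcal O(K_P+kH)\otimes\mathcal J(\Delta))=0$ [La, Theorem 9.4.8].
4. **Subadjunction.** If a curve $C'$ is an lc centre, the pair being lc at its generic point, then $2g(C')-2\le(K_P+\Delta)\cdot C'$. See [Ka2], and [FH, Theorem 1.1] for pairs that need not be lc everywhere.

The next lemma is a standard form of inversion of adjunction.

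**Lemma 2.** *Suppose that $(P,\Delta)$ is lc at $p$ and that $Z\subsetneq P$ is its only lc centre through $p$. Let $b,b'\in\mathcal O_{P,p}$ have the same nonzero restriction to $Z$, and let $\theta>0$. If $(P,\Delta+\theta\operatorname{div}b')$ is not lc at $p$, then neither is $(P,\Delta+\theta\operatorname{div}b)$.*

*Proof.* Let $\gamma<\theta$ be the lc threshold of $b'$ with respect to $(P,\Delta)$ at $p$. Take a log resolution of $\Delta+\operatorname{div}b'$ near $p$. Consider the divisors on it that meet the fibre over $p$ and have log discrepancy zero for $\Delta+\gamma\operatorname{div}b'$.

They are of two kinds. Those along which $b'$ has order zero are lc places of $\Delta$, so they have centre $Z$. Such divisors exist, because $Z$ is an lc centre and $b'|_Z\ne0$. Those along which $b'$ has positive order exist by the definition of $\gamma$. By (2), a divisor $E_1$ of the first kind meets a divisor $E_2$ of the second kind at a point over $p$.

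Let $v$ be the monomial valuation with weights $(w,1)$ along the component of $E_1\cap E_2$ through this point. Its centre contains $p$, and its log discrepancy for $\Delta$ is $\gamma v(b')$. Moreover $v(b')=\operatorname{ord}_{E_2}b'>0$ and $v(\mathcal I_Z)\ge w$. For a large integer $w$ we get $v(b)=v(b')$. Then $v$ has negative log discrepancy for $\Delta+\theta\operatorname{div}b$. ∎

*Proof of Proposition 1.* We consider effective $\mathbb Q$-divisors $\Delta\sim_{\mathbb Q}tH$ that are defined over $K$ and lc along $\Gamma$. The centres $Z_p$, for $p\in\Gamma$, are conjugate, so they have a common dimension $j$. Their union $Z$ is defined and irreducible over $K$. If $p\in Z_{p'}$, then $Z_p\subset Z_{p'}$, so the two are equal. Thus $Z=Z_p$ near $p$.

We use two operations.

**Tie-breaking.** *If $Z\ne P$, we can make $Z_p$ the only lc centre through $p$, for every $p\in\Gamma$, while changing $t$ arbitrarily little.*

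Let $A$ be a general member of $|\mathcal I_Z(aH)|$ defined over $K$, with $a\gg0$. Take a log resolution of $(\Delta,\mathcal I_Z)$. Let $E_i$ be the components of the resulting normal crossing divisor that meet the fibre over $p$, and let $l_i\ge0$ be their log discrepancies for $\Delta$. Their log discrepancies for $(1-\varepsilon)\Delta+\gamma A$ are
$$l_i+\varepsilon\operatorname{ord}_{E_i}\Delta-\gamma\operatorname{ord}_{E_i}\mathcal I_Z .$$
For small rational $\varepsilon>0$, take the largest $\gamma$ keeping these numbers nonnegative. Then $\gamma=O(\varepsilon)$. The value zero occurs only when $l_i=0$ and $\operatorname{ord}_{E_i}\mathcal I_Z>0$. So every new lc centre through $p$ is an old one contained in $Z_p$, and hence equals $Z_p$. By conjugation, the same divisor works at every point of $\Gamma$.

**Cutting.** *Suppose that $j\ge1$, and that ties have been broken if $Z\neq P$. Let $\lambda$ be rational, with*
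$$\lambda>q^2\rho\ \text{ if } j\ge2,\qquad \lambda>\delta/\deg Z\ \text{ if } j=1 .$$
*Then we can lower $j$ while increasing $t$ by at most $\lambda$.*

Put $\beta=q$ if $j\ge2$ and $\beta=1$ if $j=1$. Let $\mu=\operatorname{mult}_pZ$. By (1), $\mu\le q^j$, and $\mu=1$ when $j=1$. For $j\ge2$ we have $\rho^j\deg Z\ge\rho^2\alpha\ge\delta$. So in both cases
$$\lambda^j\deg Z>\delta\mu\beta^j .$$
Compare the leading terms of the Hilbert and Hilbert–Samuel polynomials. For large divisible $a$, there is a nonzero section of $\mathcal O_Z(a\lambda H)$, defined over $K$, that lies in $\mathfrak m_{Z,p}^{a\beta+1}$ for all $p\in\Gamma$. It is nonzero on every $Z_p$, because $Z$ is irreducible over $K$. By Serre vanishing, it extends to a section $b$ on $P$ defined over $K$. Put $B=\frac1a\operatorname{div}b$.

We claim that $\Delta+B$ is not lc at $p$. If $j\ge2$, lift $b|_Z$ locally to $b'\in\mathfrak m_{P,p}^{aq+1}$. If $j=1$, lift it to $b'=(\text{unit})\cdot z^l$, where $z$ is a local coordinate and $l>a$. In both cases $\frac1a\operatorname{div}b'$ is not lc at $p$. The claim follows from Lemma 2, or from $b=b'$ when $Z=P$.

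Let $\gamma<1$ be the lc threshold of $B$ with respect to $\Delta$ at $p$. It is rational and independent of $p\in\Gamma$. The minimal centre of $\Delta+\gamma B$ at $p$ lies in $Z_p\cap\operatorname{Supp}B$, so its dimension is less than $j$.

**Conclusion.** We can never reach $j=0$ with $t<k$. Otherwise, after tie-breaking, the points of $\Gamma$ would be isolated points of the scheme defined by $\mathcal J(\Delta)$. By (3), they would impose independent conditions on $|K_P+kH|$.

Start with $\Delta=0$, and cut and break ties as long as $j\ge2$. This takes at most $q-1$ cuts, so we can arrive at $j\le1$ with $t<q^3\rho=\tau$. Since $\tau<k$, we have $j=1$. Put $C=Z$.

If $\delta/\deg C<k-\tau$, one more cut gives $j=0$ with $t<k$, which is impossible. This proves the degree bound. The genus bound follows from (4). ∎

## 4. Slicing and lifting

Call a complete intersection **generic** if the coefficients of its equations $f_1,\dots,f_r$ are algebraically independent over $\mathbb Q$. We allow $r=0$, in which case $X=\mathbb P^N$ and $D=1$.

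It suffices to prove Theorems A and B for generic $X$. Indeed, the degrees of $Y$ and $W$ in these theorems are bounded. Using Chow varieties, the set of tuples $(f_i)$ for which the conclusion holds is therefore constructible over $\mathbb Q$. If it contains the generic tuples, it contains a nonempty Zariski open set.

The following positivity lemma is due to Clemens, Ein and Voisin (see [Ei, V2]).

**Lemma 3.** *Let $X$ be generic of dimension $n$, and let $\nu:\tilde C\to X$ be the normalization of an integral curve $C\subset X$. Put $\mathcal N=(\nu^*T_X/T_{\tilde C})/\text{torsion}$. Then $\mathcal N(1)$ is globally generated. Consequently:*

*(a) the line bundle $\omega_{\tilde C}\otimes\nu^*\big(\omega_X^{-1}(n-1)\big)$ has a nonzero section;*

*(b) a nonzero section of $\mathcal N(1)$ has at most $2g(C)-2-K_X\cdot C+(n-1)\deg C$ zeros.*

*Proof.* Let $B=\bigoplus S_{d_i}$, and let $\mathcal X\subset B\times\mathbb P^N$ be the universal complete intersection. Over $\mathbb P^N$, it is the total space of $\bigoplus E_{d_i}$, where $E_a=\ker(S_a\otimes\mathcal O\to\mathcal O(a))$.

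The bundle $E_a(1)$ is a quotient of $S_{a-1}\otimes\Omega^1(2)$, so it is globally generated. The vector fields of the $GL_{N+1}$-action on $\mathcal X$ generate the pullback of $T_{\mathbb P^N}$. Hence $T_{\mathcal X}(1)$ is globally generated.

Because $X$ is generic, spreading out extends $\nu$ to a smooth family of curves mapping to $\mathcal X$, over an analytic neighbourhood of $(f_i)$ in $B$. The normal sheaf of this map restricts to $\nu^*T_X/T_{\tilde C}$ on $\tilde C$. So $\mathcal N(1)$ is a quotient of $\nu^*T_{\mathcal X}(1)$, and is globally generated.

The line bundle in (a) is $\det(\mathcal N(1))$ twisted by the effective divisor of the torsion. This proves (a). Quotient bundles of $\mathcal N(1)$ have nonnegative degree, so line subbundles have degree at most $\deg\mathcal N(1)$. This proves (b). ∎

**Setup.** Let $X$ be generic, with $r\ge1$ and $d_r\ge2$. Write $X=M\cap F$, where $M=\{f_1=\dots=f_{r-1}=0\}$ and $F=\{f_r=0\}$. Let $Y\subset X$ have dimension $m\ge1$, codimension $c\ge1$ and degree $\delta$. Put $q=c+1$, and let $H$ be the hyperplane class.

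Choose a countable algebraically closed field $K_0\subset\mathbb C$ over which the $f_i$ and $Y$ are defined. Choose linear forms $u=(u_1,\dots,u_m)$ whose coefficients are algebraically independent over $K_0$. Let $K$ be the field they generate over $K_0$, and put
$$L=\{u_1=\dots=u_m=0\},\qquad P=M\cap L,\qquad\Gamma=Y\cap L .$$

Restriction of forms to $L$ is a surjective linear map defined over $\mathbb Q(u)$. So $P$ is a generic complete intersection in $L$, of dimension $q$.

The set $\Gamma$ consists of $\delta$ smooth points of $Y$ at which $L$ is transverse to $Y$. The incidence variety $\{(y,u):y\in Y,\ u(y)=0\}$ is irreducible. Hence the points of $\Gamma$ are conjugate over $K$, and each is a generic point of $Y$ over $K_0$.

**Lemma 4.** *Write $K_P=\kappa H$. Then $\Gamma$ satisfies $CB(\kappa+d_r-c)$. In particular, it fails to impose independent conditions on $|K_P+(d_r-c)H|$.*

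*Proof.* Cut $X$ and $Y$ by $u_1,\dots,u_{m-1}$. We obtain an integral curve $Y_1$ on a generic complete intersection of dimension $q$ with canonical class $(\kappa+d_r-1)H$. Put $a=\kappa+d_r-c$. Lemma 3(a) gives a nonzero section $\omega$ of $\omega_{\tilde Y_1}(1-a)$.

We can choose $\omega$ over the algebraic closure of $K_0(u_1,\dots,u_{m-1})$. It then vanishes at no point of $\Gamma$. For $G\in S_a$, the differential $G\omega/u_m$ has at most simple poles, all in $\Gamma$. Its residue at $p\in\Gamma$ vanishes exactly when $G(p)=0$. The residue theorem gives $CB(a)$.

The last assertion follows because $P$ is projectively normal. ∎

**Proposition 5.** *Assume that every $m$-dimensional subvariety of $X$ of degree less than $\delta$ is a section. Suppose that $\Gamma$ lies on a reduced curve $C\subset P$ of degree $e$, defined and irreducible over $K$, such that:*

*(i) $e<D$ and $e\,d_r<2\delta$;*

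*(ii) every complex component $C'$ of $C$ satisfies*
$$2g(C')-2-K_P\cdot C'+c\deg C'\le\tfrac12d_r\deg C' .$$

*Then $Y=F\cdot V$ for a subvariety $V\subset M$ of dimension $m+1$.*

*Proof.* **Step 1: lifting the curve.** The components of $C$ are conjugate and cover $\Gamma$. So a component $C'$ contains at least
$$\frac{\delta}{e}\deg C'>\frac{d_r}2\deg C'$$
points of $\Gamma$. Let $\nu:\tilde C\to C'$ be the normalization, and mark one preimage of each of these points.

These data are defined over a finite extension of $K$. Spread them out over a $K_0$-variety that is étale over the space of tuples $u$. We obtain a smooth family of marked curves, with irreducible total space $\mathcal C$, and a morphism $\Phi:\mathcal C\to M$. The curve over $u$ maps into $\{u=0\}$, and the marked points map into $Y$.

Let $\mathcal N$ and $\mathcal N_M$ be the normal sheaves of $\nu$ in $P$ and in $M$, modulo torsion. There is an exact sequence of vector bundles
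$$0\to\mathcal N\to\mathcal N_M\xrightarrow{du}\mathcal O_{\tilde C}(1)^{\oplus m}\to0 .$$
Differentiating the family in a direction $w=(w_1,\dots,w_m)\in S_1^{\oplus m}$ gives a section $v_w$ of $\mathcal N_M$, with $du(v_w)=-w$.

Fix a coordinate $x_0$ that is not identically zero on $C'$. Let $\epsilon_j$ be the tuple with $x_0$ in place $j$ and zeros elsewhere. Then
$$s_w=x_0v_w-\sum_{j=1}^m w_jv_{\epsilon_j}$$
is killed by $du$, so it is a section of $\mathcal N(1)$.

A marked point over $p\in\Gamma$ moves inside $Y$. At this point, $v_w$ is therefore represented by a vector $t_w\in T_pY$ with $du(t_w)=-w(p)$. The corresponding representative of $s_w$ lies in $T_pY\cap T_pL=0$. So $s_w$ vanishes at every marked point. By (ii) and Lemma 3(b), applied to $P$, we get $s_w=0$.

It follows that, at a general point of $\tilde C$, all the $v_w$ lie in the span of the $m$ vectors $v_{\epsilon_j}$. Since $\tilde C$ is a geometric generic fibre of the family, $\Phi$ has generic rank at most $m+1$.

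Let $V\subset M$ be the closure of the image of $\Phi$. It is defined over $K_0$ and contains a generic point of $Y$, so it contains $Y$. Its generic slice $V\cap L$ contains the curve $C'$, so $\dim V=m+1$. By Bertini's theorem, $V\cap L$ is integral. Hence $\deg V=\deg C'\le e$.

**Step 2: there is no residual intersection.** By (i), $e<\delta$. If $V\subset X$, a general hyperplane slice of $V$ would be a section of $X$, by hypothesis. This is impossible, since its degree is less than $D$. Hence
$$F\cdot V=Y+R,\qquad R\ge0,\qquad\deg R\le e\,d_r-\delta<\delta .$$

Suppose that $R$ has a component $Y'$. Then $Y'=X\cdot W$ for a variety $W$ of some degree $b$. We have $V\not\subset W$, since otherwise $Y\subset X\cap W=Y'$, whereas $\deg Y'<\delta$.

Choose a form $G$ of degree $b$ vanishing on $W$ but not on $V$. Then $Y'$ is a component of $V\cap\{G=0\}$, and Bézout's theorem gives
$$bD=\deg Y'\le b\deg V\le be .$$
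This contradicts $e<D$. So $R=0$. ∎

## 5. Proofs of Theorems A and B

*Proof of Theorem A.* Fix $c$ and $\sigma$. We argue by induction on $r$, for all $N$ at once, and then on $\delta=\deg Y$. For $r=0$, every subvariety is a section. Let $r\ge1$, and use the Setup.

Curves in $P$ have codimension $c$, and $P$ is generic with $r-1$ equations. By induction, a curve in $P$ has degree either greater than $\sigma D/d_r$ or divisible by $D/d_r$. By slicing, every positive-dimensional subvariety of $P$ therefore has degree at least $\alpha=D/d_r$.

Put
$$\rho=\sqrt{\sigma d_r},\qquad\tau=q^3\rho,\qquad k=d_r-c .$$
Then $\rho^2\ge\delta/\alpha$. The hypothesis $d_r\ge9q^6\sigma$ gives $\tau\le d_r/3$ and $c<d_r/6$. Hence
$$k-\tau>d_r/2,\qquad\tau+c<d_r/2 .$$

By Lemma 4, Proposition 1 applies. It gives a curve $C$ of degree
$$e<\frac{2\delta}{d_r}\le\frac{2\sigma D}{d_r}<D .$$
This is condition (i) of Proposition 5. Condition (ii) follows from the genus bound and $\tau+c<d_r/2$.

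So $Y=F\cdot V$, where $V\subset M$ has codimension $c$ and degree $\delta/d_r\le\sigma\deg M$. By induction on $r$, $V=M\cdot W$ for some variety $W$. Therefore $Y=X\cdot W$. ∎

*Proof of Theorem B.* We argue by induction on $\delta$. The inequality $1\le\delta<d(d-4q+6)/4$ forces $d\ge2q$ and $d>4q-6$. In the Setup, $M=\mathbb P^N$ and $P=\mathbb P^q$. By Lemma 4, $\Gamma$ satisfies $CB(k)$ with $k=d-2q$.

Put $h=\lceil d/2\rceil-2q+3$. Since $q\ge2$,
$$h(k+3-h)=h\lfloor d/2\rfloor\ge\frac{d(d-4q+6)}4>\delta .$$
Theorem D gives an integer $s\le h-1<d/2-2q+3$ with
$$\delta\ge s(d-2q+3-s)>sd/2 .$$
It also gives a reduced curve of degree at most $s$, defined over $K$ and containing $\Gamma$. Let $C$ be a $K$-irreducible component of this curve that contains $\Gamma$. Then condition (i) of Proposition 5 holds.

Let $C'$ be a complex component of $C$, of degree $e'\le s$. Projecting it birationally into a plane gives $2g(C')-2\le e'(e'-3)$. Hence
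$$2g(C')-2-K_P\cdot C'+ce'\le e'(e'+2q-3)<\tfrac12de' ,$$
which is condition (ii). Proposition 5 now gives $Y=X\cdot V$. ∎

## 6. Proof of Theorem C

Like Voisin's example [V1], ours is a residual curve. Assume $d=d_1$.

Let $\varphi:\mathbb P^1\times\mathbb P^{r+1}\to\mathbb P^N$ be given by general sections of $\mathcal O(1,1)$. Since $N\ge r+3$, the map $\varphi$ is finite and birational onto a variety $T$ of degree $r+2$. Let $T^\circ\subset T$ be a dense open set over which it is an isomorphism.

For general $X$, the preimage $\Sigma=\varphi^{-1}(X)$ is a smooth irreducible surface meeting $\varphi^{-1}(T^\circ)$. The classes $h_1,h_2$ of $\mathcal O(1,0)$ and $\mathcal O(0,1)$ on $\Sigma$ satisfy
$$h_1^2=0,\qquad h_1h_2=D,\qquad h_2^2=rD .$$
In particular, they are linearly independent.

Write $g(t,x)=\varphi^*f_1$. Containing the line $\varphi(\mathbb P^1\times\{x\})$ imposes $d+1>r+1$ conditions on $f_1$. So, for general $f_1$, there is no $x$ with $g(\cdot,x)\equiv0$.

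Fix a general $t_0\in\mathbb P^1$. The section $g(t_0,\cdot)$ of $\mathcal O_\Sigma(0,d)$ is then nonzero at any finitely many points prescribed in advance. It vanishes on the fibre $\Sigma_{t_0}$. Its divisor is therefore $\Sigma_{t_0}+R$, where $R$ is effective of class $-h_1+dh_2$, and every component of $R$ meets $\varphi^{-1}(T^\circ)$. The degree of $R$ is
$$R\cdot(h_1+h_2)=\big((r+1)d-1\big)D .$$
Suppose, for a contradiction, that for each component $R_i$ of $R$ the curve $\varphi(R_i)$ is a section $X\cdot W_i$.

We first show that $W_i\subset T$. Let $W^{(j)}$ be the intersection cycle of $W_i$ with $f_1,\dots,f_j$. Each $W^{(j)}$ is integral, because the last one, $\varphi(R_i)$, is. By Bézout's theorem, a form of degree $r+2<d_j$ that vanishes on $W^{(j)}$ also vanishes on $W^{(j-1)}$. Since $T$ is cut out by forms of degree $r+2$, we get $W_i\subset T$.

The strict transform of $W_i$ is a prime divisor on $\mathbb P^1\times\mathbb P^{r+1}$. Its restriction to $\Sigma$ is exactly $R_i$, because $\varphi$ is finite and is an isomorphism over the generic point of $\varphi(R_i)$. So each $R_i$ has class $a_ih_1+b_ih_2$ with $a_i,b_i\ge0$. This contradicts $R\sim-h_1+dh_2$. ∎

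## 7. Proof of Theorem E

A finite set of nonzero vectors is *connected* if it has no partition into two nonempty parts whose spans meet only in $0$. We use the splitting theorem of Lovitz and Petrov [LPe]:

> Over any field, a connected set of product tensors $x_{a,1}\otimes\dots\otimes x_{a,k}$ spans a space of dimension at least $1+\sum_{j=1}^k(\dim\langle x_{a,j}\rangle_a-1)$.

(The case $k=1$ is trivial.)

Assume that $\Gamma$ is nonempty, and represent each $p\in\Gamma$ by a vector $v_p$. The condition $CB(k)$ says that each $v_p^{\otimes k}$ lies in the span of the others. Partition $\Gamma$ into parts $\Gamma_1,\dots,\Gamma_l$ such that the corresponding sets of tensors are connected and their spans form a direct sum.

Each tensor then lies in the span of the others in its own part. So the tensors of each part are linearly dependent, and $\Gamma_i$ spans a projective space of dimension $n_i\ge1$. The splitting theorem gives $|\Gamma_i|-1\ge kn_i+1$. Summing,
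$$k\sum_i n_i+2l\le|\Gamma|\le(e+1)k+1 .$$
Hence $\sum n_i\le e$. ∎
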